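# Co-Context-Free Groups Are Not Closed under Free Products

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finitely generated group is co-context-free if the words that do not represent the identity form a context-free language. Holt, Rees, Röver and Thomas introduced this class in 2005 and conjectured that it is not closed under free products. Our main result proves the conjecture: $\mathbb Z^2*\mathbb Z$ is not co-context-free. The key is that every grammar for a co-word problem has a bidirected part, in which derivation steps can be undone, and that this part induces a faithful action of the group.

As a first ingredient, we determine how a subgroup $\mathbb Z^2$ constrains such an action. This already shows that $C\wr\mathbb Z^2$ is not co-context-free for any nontrivial $C$. Finally, we show that co-context-free torsion groups are finite. In particular, Grigorchuk's group is not co-context-free.

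## 1 Introduction

The *co-word problem* of a finitely generated group is the set of words over its generators that represent a nontrivial element. The group is *co-context-free* (coCF) if this language is context-free. While the word problem is context-free only for virtually free groups [12], coCF groups are plentiful. Holt, Rees, Röver and Thomas [8] showed that the class is closed under finitely generated subgroups, direct products, finite-index overgroups, and wreath products with virtually free top group. Thompson's group $V$ is coCF [11], and Lehnert's conjecture asserts that every coCF group embeds in $V$ (see [2]).

**Open problems.** It is hard to show that a group is *not* coCF. The method of [8] rests on semilinearity and handles polycyclic and Baumslag–Solitar groups. To our knowledge, the following three problems have remained open.

The first is the conjecture of [8] that coCF groups are not closed under free products, with $\mathbb Z^2*\mathbb Z$ as the candidate. The closest result is that of Bleak and Salazar-Díaz [3], who proved that this group does not embed in $V$. This made it a test case for Lehnert's conjecture.

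The second is whether $\mathbb Z\wr\mathbb Z^2$ is coCF. This is the basic case of the conjecture in [8] that the top group of a nontrivial coCF wreath product must be virtually free. Corwin [5] showed that it does not embed in $V$.

The third is whether Grigorchuk's infinite torsion group is coCF (see [2, 4]). Its co-word problem is indexed [9], and even ET0L [4]. Röver [16] showed that finitely generated torsion subgroups of $V$ are finite.

**Bidirectedness.** Orlikowski and Zetzsche [15] study counter systems in which each transition has an opposite, with inverse label and inverse effect. They prove that disjoint languages of such systems are regularly separable. Their key idea is to pad a run with many copies of each cycle together with its opposite. The padding has no effect, but afterwards cycles can be used with negative multiplicity. In this way a monoid of possible modifications becomes a group.

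We carry this idea over to grammars, without using any theorem of [15]. A grammar for a co-word problem need not have opposite rules. Its *language*, however, is closed under inserting a word followed by its inverse. Enough padding of this kind forces pumps without effect into every derivation, and each piece of such a pump has an opposite.

**Contributions.** Our *main result* is that $\mathbb Z^2*\mathbb Z$ is not coCF (Theorem 5.1). It follows that a right-angled Artin group is coCF exactly if it is a direct product of free groups. On the way, we show that $C\wr\mathbb Z^2$ is not coCF for nontrivial $C$ (Corollary 4.2). Our *second main result* is that coCF torsion groups are finite (Theorem 6.1). Since $V$ is coCF, these results strengthen the non-embedding theorems quoted above.

**Key insights.** The reversible pumps of a grammar generate subgroups that avoid any given nontrivial element, and this gives a faithful action. We then choose the padding so as to control point stabilisers. Padding with a large asymmetric hexagon in $\mathbb Z^2$ shows that each point is fixed by one of finitely many nonzero vectors.

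In $\mathbb Z^2*\mathbb Z$, a second padding yields noncommuting elements $y,\gamma$ such that $\gamma$ moves few of the points that $y$ moves. This forces a relation between them. The construction of $\gamma$ and the final relation adapt the strategy of [3]. The new work lies in obtaining the action from an arbitrary nondeterministic grammar. Groups of cycles were used earlier for counter automata accepting word problems [7].

In a torsion group every pump is reversible. There we use paddings of several incompatible scales to disable the components of the grammar one at a time.

**Structure of the paper.** Section 2 fixes notation, and Section 3 builds actions from reversible pumps. Sections 4, 5 and 6 treat $\mathbb Z^2$, free products and torsion groups. Two routine proofs are in Appendix A.

## 2 Preliminaries

**Words and groups.** Let $\Sigma$ be a finite alphabet with an involution $s\mapsto\bar s$. Let $w\mapsto[w]$ be a morphism from $\Sigma^*$ onto a group $G$, with $[\bar s]=[s]^{-1}$. We call $[w]$ the *value* of $w$, and write $\bar w$ for the formal inverse of $w$. For each $g\in G$ we fix a word $w_g$ of value $g$.

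A *loop* is a nonempty word of value $1$. A *cut* of a word is a gap between two letters or one of the two ends. Its *position* is the value of the prefix before it. Groups act on the right.

The co-word problem is $\{w\mid [w]\ne1\}$. Its context-freeness does not depend on $\Sigma$ and passes to finitely generated subgroups [8].

**Grammars.** Grammars are in Chomsky normal form, and every nonterminal derives some word. We write $\nu$ for the number of nonterminals and put $k=2^\nu$. Each node of a derivation tree has a *yield*, which is delimited by two cuts, its *left end* and its *right end*.

A *context* from $B$ to $C$ is a derivation $B\Rightarrow^*uCv$ with terminal words $u,v$, its left and right *sides*. The path from $B$ to $C$ is its *spine*, and the subtrees hanging off the spine are its left and right *side trees*. A *pump at $B$* is a context from $B$ to $B$. Two nonterminals are in the same *component* if there are contexts from each to the other.

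A tree *contains a pump* if a nonterminal repeats on a branch. A tree containing no pump has at most $k$ letters. A tree with more than $n\ge1$ letters has a subtree whose number of letters lies in $(n,2n]$. We also use the following form of Ogden's lemma [14], proved in Appendix A.

**Lemma 2.1.** *Label the cuts of the yield of a tree with at most $\lambda$ labels, and mark more than $2^{\nu\lambda^2}$ letters. Then the tree contains a pump with a marked letter such that each side begins and ends at cuts with equal labels.*

## 3 Bidirected pumps

**Reversible contexts.** The *value* of a context $B\Rightarrow^*uCv$ is $([u],[v]^{-1})\in G\times G$. Values multiply when contexts are composed. A pump is *neutral* if its value is $(1,1)$. A context from $B$ to $C$ is *reversible* if some context from $C$ to $B$ has the inverse value.

The values of the reversible pumps at $B$ form a group $K(B)$. Put
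$$L(B)=\{s\mid(s,1)\in K(B)\},\qquad R(B)=\{t\mid(1,t)\in K(B)\}.$$
By inserting a pump at a node labelled $B$, we can insert any element of $L(B)$ at its left end, or any element of $R(B)$ at its right end. The other side of the pump contributes the value $1$.

**Lemma 3.1.**

1. *If two reversible contexts from $B$ to $C$ have values $(s,t)$ and $(s',t')$, then $(s's^{-1},t't^{-1})\in K(B)$. Moreover, $L(B)=sL(C)s^{-1}$ and $R(B)=tR(C)t^{-1}$.*
2. *In a neutral pump, the context from the root to any spine node is reversible.*

*Proof.* For (1), compose with the opposite context. This also gives $K(B)=(s,t)K(C)(s,t)^{-1}$. For (2), the remainder of the pump is an opposite. ∎

Reversing all rules and inverting all letters gives the *mirrored grammar*, in which $L$ and $R$ are exchanged. We use it to transfer statements from left sides to right sides.

**Padding.** Let $\rho$ be a loop. A nonempty word $u$ *runs along $\rho$ from $x$* if $|\rho|$ divides $|u|$ and $u$ occurs in $\rho\rho\rho\cdots$ starting at a cut with position $x$. Then $u$ is a loop.

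**Lemma 3.2.** *Fix words $u_0,\dots,u_m$ and loops $\rho_1,\dots,\rho_m$, and let $n$ be large. Then every derivation tree of $u_0\rho_1^nu_1\cdots\rho_m^nu_m$ contains, for each $j$, a pump with the following properties. One side lies strictly inside the block $\rho_j^n$ and runs along $\rho_j$. The other side is empty or runs along some $\rho_i$.*

*Proof.* Label each cut strictly inside block $i$ by $i$ and its offset modulo $|\rho_i|$. Give every other cut its own label. The number of labels is independent of $n$. Mark block $j$ and apply Lemma 2.1. ∎

**From pumps to actions.** The next proposition turns information about these pumps into an action.

**Proposition 3.3.** *Fix a grammar for the co-word problem of $G$, loops $\rho_1,\dots,\rho_m$, and finite sets $J_1,\dots,J_m\subseteq G$. Suppose that every pump at any $B$, each of whose sides is empty or runs along some $\rho_i$, satisfies the following:*

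- *if its left side runs along $\rho_e$ from $x$, then $xL(B)x^{-1}$ meets $J_e$;*
- *if its right side runs along $\rho_e$ from $x$, then $xR(B)x^{-1}$ meets $J_e$.*

*Then $G$ has a faithful action in which the stabiliser of every point meets every $J_e$.*

*Proof.* Fix $g\neq1$, a finite set $P\subseteq G$ and $q\in\mathbb N$. A *choice on $P$* assigns an element $\chi(p,e)\in J_e$ to each $p\in P$ and $e\le m$. Let $c$ be the number of choices. For large $n$, take a derivation tree of
$$w_g\Big(\prod_{p\in P,\ e\le m}w_p\,\rho_e^n\,\bar w_p\Big)^{qc}.$$
By Lemma 3.2 and the hypothesis, each block with index $(p,e)$ has some $j\in J_e$ such that inserting a pump can change the value of that block to any power of $j$. These insertions are independent of each other.

Thus each of the $qc$ rounds determines a choice, and some choice $\chi$ occurs $q$ times. If $z$ is a product of at most $q$ elements $p\chi(p,e)^{\pm1}p^{-1}$, then the grammar generates a word of value $gz$. Hence $z\neq g^{-1}$.

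By compactness there is a choice $\chi$ on all of $G$ such that $g$ lies outside the subgroup $H_g$ generated by all $p\chi(p,e)p^{-1}$. In the action on the right cosets of $H_g$, the element $\chi(p,e)$ fixes $H_gp$, and $g$ moves $H_g$. Take the disjoint union of these actions over all $g\ne1$. ∎

## 4 Free abelian subgroups

In this section we prove the following.

**Theorem 4.1.** *Let $G$ be coCF and let $A\le G$ be isomorphic to $\mathbb Z^2$. There are a finite set $D\subseteq A\setminus\{1\}$ and a faithful action of $G$ in which every point is fixed by an element of $D$.*

The following consequence uses an argument about stabilisers in the spirit of [10].

**Corollary 4.2.** *If $C$ is nontrivial and finitely generated, then $C\wr\mathbb Z^2$ is not coCF.*

*Proof.* Passing to a subgroup, we may assume that $C$ is $\mathbb Z$ or $\mathbb Z/p$ with $p$ prime. The base group is then the additive group of the integral domain $W=C[A]$, where $A=\mathbb Z^2$. Suppose there is an action as in Theorem 4.1, and let $\xi$ be a point.

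Identify the orbit $\xi W$ with $Y=W/W_\xi$, where $W_\xi$ is the stabiliser of $\xi$ in $W$. If $d\in D$ fixes a point of this orbit, then $d$ normalises $W_\xi$, and its fixed points in the orbit form a coset of the kernel of $1-d$ on $Y$. These cosets cover $Y$.

By Neumann's lemma [13], if $n$ cosets cover a group, then one of the subgroups has index at most $n$. So $|(1-d)Y|\le|D|$ for some such $d$. With $q=|D|!$, it follows that $(1-d)(1-d^q)W\subseteq W_\xi$. Hence the nonzero element $\prod_{d\in D}(1-d)(1-d^q)$ of $W$ fixes every point, contradicting faithfulness. ∎

**An asymmetric loop.** Let the letters $a,b$ represent a basis of $A$, and fix a grammar for the co-word problem. Let $\Pi$ be the closed polygonal curve with vertices $(0,0),(2,0),(2,1),(1,1),(1,3),(0,3)$. The loop
$$\tau_m=a^{2m}\,b^m\,\bar a^{m}\,b^{2m}\,\bar a^{m}\,\bar b^{3m}$$
traces $m\Pi$.

The only affine bijection preserving $\Pi$ is the identity. Indeed, such a map fixes the unique reflex vertex $(1,1)$, and hence the opposite vertex $(0,0)$. If it is not the identity, it exchanges $(2,0)$ and $(0,3)$. But then it sends $(1,1)$ to $(2/3,3/2)$.

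**Lemma 4.3.** *For some $m$, the following holds for every pump at any $B$, each of whose sides is empty or runs along $\tau_m$. If the left side is nonempty, then $L(B)\cap A$ is nontrivial. If the right side is nonempty, then $R(B)\cap A$ is nontrivial.*

We first show how the lemma gives the theorem.

*Proof of Theorem 4.1.* Let $D$ contain one nontrivial element of each nontrivial group $L(B)\cap A$ and $R(B)\cap A$. All positions in $\tau_m$ lie in the abelian group $A$. So Proposition 3.3 applies with $\rho_1=\tau_m$ and $J_1=D$. ∎

*Proof of Lemma 4.3.* Write $A$ additively. Suppose that for infinitely many $m$ there is a counterexample at the same $B$ and on the same side. The direction in which $\Pi$ is traced will not matter. So by mirroring we may assume that the left side is nonempty and $L(B)\cap A=0$.

*Side trees are small.* Suppose a left side tree contains a pump whose letters sum to $z$. Doubling and deleting it give pumps at $B$ with values $(z,0)$ and $(-z,0)$. Thus $z\in L(B)$, so $z=0$. Deleting such pumps repeatedly, we see that every subtree of a left side tree has a value of $\ell_1$-norm at most $k$.

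On the other hand, a factor of $\tau_m\tau_m\cdots$ of length at most $m$ has norm equal to its length. For $m\geq2k$, no such subtree therefore has a number of letters in $(k,2k]$. So left side trees have at most $k$ letters.

*The two sides are coupled.* The group $\Lambda=K(B)\cap(A\times A)$ meets $A\times0$ trivially. Hence there is a linear map $\varphi$ of $\mathbb R^2$ with $s=\varphi(t)$ for all $(s,t)\in\Lambda$.

Let $(s,t)$ be the value of the context from the root to a spine node. By Lemma 3.1, $s-\varphi(t)$ depends only on the nonterminal of that node, and not on $m$. Thus the positions $l,r\in m\Pi$ of the two ends of any spine node satisfy
$$l=\varphi(r)+c_m+O(1),\tag{1}$$
where $c_m$ is independent of the node.

The points $l$ go all the way round $m\Pi$ in steps of length at most $k$. For large $m$ they are not close to a line. So $\varphi$ is invertible and the right side is nonempty. It follows that $R(B)\cap A=0$, so right side trees also have at most $k$ letters.

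*The coupling is impossible.* By (1), the curves $m\Pi$ and $\varphi(m\Pi)+c_m$ are at bounded Hausdorff distance. Dividing by $m$ and passing to a subsequence gives $\Pi=\varphi(\Pi)+\lim c_m/m$. Therefore $\varphi$ is the identity, and $l-r=o(m)$ uniformly along the spine.

Going down the spine, however, $l$ moves forwards and $r$ moves backwards along $m\Pi$, in steps of length at most $k$, and $l$ completes a round. At some node they are half a perimeter apart, up to an error of $k$. Their distance is then $\Omega(m)$, a contradiction. ∎

**Marked grammars.** For the next section we compress the padding into one letter $\#$, with $[\#]=1$ and $\bar\#=\#$. The proof is in Appendix A.

**Lemma 4.4.** *Add to $\Sigma$ the letter $\#$ and letters $d,\bar d$ for all $d\in D$. The co-word problem over this alphabet has a grammar in which every rule $E\to\#$ is accompanied by rules $E\to d$ and $E\to\bar d$ for some $d\in D$.*

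We fix one such $d$ for each $E$, and call it the *colour* of the letters $\#$ produced by $E$. If the left side of a neutral pump at $B$ has a letter $\#$ of colour $d$ after a prefix of value $p$, then
$$pdp^{-1}\in L(B).\tag{2}$$
Indeed, replacing this letter by $d$ and by $\bar d$ gives two opposite pumps.

## 5 Free products

We now prove our main result.

**Theorem 5.1.** *The group $\mathbb Z^2*\mathbb Z$ is not coCF. In particular, coCF groups are not closed under free products.*

A graph with no induced subgraph consisting of an edge and an isolated vertex is complete multipartite. Hence a right-angled Artin group either contains $\mathbb Z^2*\mathbb Z$ or is a direct product of free groups. This dichotomy was used for subgroups of $V$ in [6]. Here it gives the following.

**Corollary 5.2.** *A finitely generated right-angled Artin group is coCF if and only if it is a direct product of free groups.*

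Let $G=A*\langle t\rangle$ with $A=\langle a,b\rangle\cong\mathbb Z^2$, and suppose that $G$ is coCF. We will establish the following lemma.

**Lemma 5.3.** *There are $y\in A\setminus\{1\}$, $\gamma\in G\setminus A$, and a faithful action of $G$ such that for each $e\in\{1,2,3\}$, every point is fixed by one of $y$, $\gamma$, $y^e\gamma y^{-e}$.*

We first deduce the theorem from it.

*Proof of Theorem 5.1.* The elements $y$ and $\gamma$ do not commute. Two noncommuting elements of a right-angled Artin group are a basis of a free subgroup [1]. So the elements $x_i=y^i\gamma y^{-i}$, for $0\le i\le3$, are also a free basis. Put
$$u=x_0x_1^{-1},\qquad v=x_2x_3^{-1},\qquad c=uvu^{-1}v^{-1}.$$
Then $c^3\ne1$. We show that $c^3$ acts trivially.

Let $F$ be the set of fixed points of $y$. For $\xi\notin F$ and $i<j$, apply Lemma 5.3 to the point $\xi y^i$ with $e=j-i$. It shows that $x_i$ or $x_j$ fixes $\xi$. So *at most one of $x_0,\dots,x_3$ moves any given point outside $F$*.

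Let $I$ be the set of points moved by both $u$ and $v$. Then $I\subseteq F$. Take $\xi\in I$, so that $\xi x_i=\xi\gamma y^{-i}$. We have $\xi\gamma\notin F$, since otherwise $u$ would fix $\xi$. Hence $\xi x_i$ lies outside $F$. It differs from $\xi$, so it is moved by $x_i$, and therefore by no other $x_j$.

Consequently $\xi u=\xi x_0$ and $\xi u^{-1}=\xi x_1$ are fixed by $v$. Likewise $\xi v$ and $\xi v^{-1}$ are fixed by $u$. Thus $c$ acts by
$$\xi\mapsto\xi v^{-1}\mapsto\xi u^{-1}\mapsto\xi.$$

Now let $\eta\notin I\cup Iu^{-1}\cup Iv^{-1}$. If $u$ moves $\eta$, then $v$ fixes $\eta$ and $\eta u$. If $v$ moves $\eta$, then $u$ fixes $\eta$ and $\eta v$. In these cases, and also if neither moves $\eta$, we get $\eta c=\eta$. So $c^3$ acts trivially, contradicting faithfulness. ∎

The rest of this section proves Lemma 5.3.

**Finding $\gamma$.** Fix the set $D$ and the grammar from Lemma 4.4. For $P\subseteq G$ and a *colouring* $\chi\colon P\to D$, let $H_\chi$ be the subgroup generated by the elements $p\chi(p)p^{-1}$, $p\in P$.

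**Claim 5.4.** *For every $r$ there is a finite $P\subseteq G$ such that, for any $r$ colourings $\chi_1,\dots,\chi_r$ of $P$, the intersection of the groups $H_{\chi_i}$ contains an element outside $A$.*

*Proof.* Membership in $H_\chi$ is witnessed by finitely many values of $\chi$. By compactness, it suffices to treat colourings of all of $G$. Let $\xi_i$ be the trivial right coset of $H_{\chi_i}$, so that $\chi_i(p)$ fixes $\xi_ip$.

Fix a translation-invariant, finitely additive probability measure on all subsets of $A$. For $j=0,\dots,r$ we construct a set $U_j\subseteq A$ of positive measure, an element $c_j\in G\setminus A$, and elements $f_{j,i}\in A$ such that
$$\xi_i\,u\,c_j=\xi_i\,u\,f_{j,i}\qquad\text{for all }u\in U_j\text{ and }1\le i\le j.$$
Since $A$ is abelian, this condition implies
$$\xi_i\,u\,c_j\,e\,c_j^{-1}=\xi_i\,u\,e\qquad\text{whenever }u,ue\in U_j\text{ and }i\le j.\tag{3}$$

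Start with $U_0=A$ and $c_0=t$. In step $j$, choose $d\in D$ such that $U=\{u\in U_{j-1}\mid\chi_j(uc_{j-1})=d\}$ has positive measure. Two of the translates $Ud^{-n}$ overlap in positive measure. So for some $e=d^n$ with $n\ge1$, the set $U_j=U\cap Ue^{-1}$ has positive measure.

Put $c_j=c_{j-1}ec_{j-1}^{-1}$. Conjugating a nontrivial element of a free factor by an element outside that factor leads out of the factor, so $c_j\notin A$. We can take $f_{j,j}=1$ by the choice of $U$, and $f_{j,i}=e$ for $i<j$ by (3).

Finally, choose distinct $u,ue\in U_r$. By (3), the element $u\,c_rec_r^{-1}\,(ue)^{-1}$ fixes every $\xi_i$, and it lies outside $A$. ∎

**Samples.** For a nonterminal $C$, let $\Delta_C$ be the set of $\delta\in\mathbb Z$ such that $C$ derives a word of value $a^\delta$. Choose a positive multiple $M$ of $(\nu k)!$ such that, whenever $|\Delta_C|\geq2$, some nonzero difference of elements of $\Delta_C$ divides $M$.

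Take $P$ from Claim 5.4 for $r=10\nu M$, and define the loop
$$\sigma=\prod_{p\in P}w_p\,\#\,\bar w_p.$$
We consider two kinds of *samples*.

1. A derivation tree from $C$ with yield $\alpha^\lambda\sigma\bar\alpha^\mu$, where $\alpha\in\{a,\bar a\}$, whose value $a^\delta$ is such that $\delta$ is the minimum or maximum of $\Delta_C$. Its *type* is $(C,\alpha,\delta,\lambda\bmod M)$.
2. A neutral pump at $C$ whose left side begins with $a^\lambda\sigma$. Its *type* is $(C,\lambda\bmod M)$.

There are at most $5\nu M$ types. For each type that occurs, fix a *standard sample* with least $\lambda$. The colours of the displayed letters $\#$ in its factor $\sigma$ give a colouring of $P$.

Do the same for the mirrored grammar and $\bar\sigma$, which has the same form as $\sigma$. This gives at most $r$ colourings in total. By Claim 5.4, some $\gamma\notin A$ lies in $H_\chi$ for all of them.

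**The second padding.** Let $\rho_T=\sigma\,a^T\sigma\,\bar a^T$.

**Claim 5.5.** *Let $T$ be sufficiently large. If the left side of a neutral pump at $B$ runs along $\rho_T$ from $x$, then $H=xL(B)x^{-1}$ contains $a^M$, $\gamma$ or $a^T\gamma a^{-T}$. The same holds for right sides and $R(B)$.*

*Proof.* Up to moving the loop $\bar\sigma$ from the end to the front, $\bar\rho_T$ equals $\bar\sigma a^T\bar\sigma\bar a^T$. So by mirroring it suffices to treat left sides. We measure positions in $\rho_T\rho_T\cdots$. After squaring the pump, its left side contains a whole factor $a^T\sigma$.

Assume $a^M\notin H$. Note that $H$ is the group of units of the monoid
$$H^+=\{xsx^{-1}\mid (s,1)\text{ is the value of a pump at }B\}.$$

Call the displayed factors $a^T$ and $\bar a^T$ *flanks*. A pump contained in a left side tree is *flat* if each of its sides is empty or lies in a flank. Put $k_1=2^{\nu(2|\sigma|+8)^2}$, and let $T>2k_1+(\nu+1)k$. We first show:

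$(*)$ If a subtree of a left side tree has more than $k_1$ letters from some flank, then it contains a flat pump.

Take a minimal such subtree. Neither child of its root contains a whole flank, so the subtree meets at most four flanks and two copies of $\sigma$. Label each cut strictly inside a flank by that flank, and give every other cut its own label. This uses at most $2|\sigma|+8$ labels, so Lemma 2.1 proves $(*)$.

*Case I: There is a flat pump.* Choose one whose top node has the shortest yield, and let $C$ be its nonterminal. Its side trees contain no pumps, and no nonterminal repeats on its spine below the top. So it has at most $\nu k$ letters.

Let $z$ be the exponent sum of these letters. All positions in flanks lie in $\langle a\rangle$, so doubling and deleting the flat pump show that $a^{\pm z}\in H^+$. Since $a^M\notin H$, we get $z=0$. Thus the flat pump has the form $C\Rightarrow^*\alpha^sC\bar\alpha^s$, where $s$ divides $M$.

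The subtree below it contains no flat pump. By $(*)$ it contains no whole flank, so its yield is $\alpha^\lambda\sigma\bar\alpha^\mu$ for some $\lambda,\mu$. Let $a^\delta$ be its value.

Replacing this subtree by other derivations from $C$ shows that $a^{\delta'-\delta}\in H^+$ for all $\delta'\in\Delta_C$. If these differences had both signs, the submonoid of $\mathbb Z$ they generate would be a subgroup containing $M$, and $a^M$ would lie in $H$. Hence $\delta$ is the minimum or maximum of $\Delta_C$, and the subtree is a sample of the first kind.

Replace it by the standard sample of its type, with yield $\alpha^{\lambda_0}\sigma\bar\alpha^{\mu_0}$. The number $\lambda-\lambda_0=\mu-\mu_0$ is a nonnegative multiple of $s$. So further copies of the flat pump restore the original yield.

We obtain a neutral pump at $B$ with the same sides as before, in which one copy of $\sigma$ carries a standard colouring $\chi$. This copy starts at a position $\xi\in\{1,a^T\}$. By (2), $\xi H_\chi\xi^{-1}\le H$, and therefore $\xi\gamma\xi^{-1}\in H$.

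*Case II: There is no flat pump.* Consider a factor $a^T\sigma$ of the left side. By $(*)$, each side tree has at most $k_1$ letters from this flank. The side trees lying inside the flank have at most $k$ letters each.

By the choice of $T$, two spine nodes with the same nonterminal $C$ have their left ends in this flank, at positions $a^i$ and $a^{i+s}$ with $0<s\le\nu k$. Lemma 3.1 gives
$$a^iL(C)a^{-i}=H=a^{i+s}L(C)a^{-i-s}.$$
Hence $a^M$ normalises $H$.

Rotating our neutral pump so that it starts at the first of these nodes gives a sample of the second kind, with $\lambda=T-i$. Let the standard sample of this type begin with $a^{\lambda_0}\sigma$. Then $a^{\lambda_0}\gamma a^{-\lambda_0}\in L(C)$ by (2), and so $a^{i+\lambda_0}\gamma a^{-i-\lambda_0}\in H$. As $i+\lambda_0\equiv T\pmod M$, we conclude that $a^T\gamma a^{-T}\in H$. ∎

*Proof of Lemma 5.3.* Let $T$ be a large multiple of $M$, and put $y=a^T$. By Claim 5.5, Proposition 3.3 applies to the loops $\rho_T,\rho_{2T},\rho_{3T}$ with $J_e=\{y,\gamma,y^e\gamma y^{-e}\}$. ∎

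## 6 Torsion groups

We turn to our second main result.

**Theorem 6.1.** *Every coCF torsion group is finite. In particular, Grigorchuk's group is not coCF.*

A *padding* is a non-erasing morphism $h\colon\Sigma^*\to\Sigma^*$ that preserves values. A nonterminal is *$h$-short* if it derives only finitely many factors of words in $h(\Sigma^*)$.

**Lemma 6.2.** *Let $G$ be a torsion group. Consider any grammar over $\Sigma$ in which all groups $L(B)$ and $R(B)$ have infinite index in $G$. Then for some padding $h$, all nonterminals are $h$-short.*

*Proof of Theorem 6.1.* Suppose $G$ is infinite, and take a grammar for its co-word problem. Choose $g\ne1$ in a finite-index normal subgroup that lies in all those $L(B)$ and $R(B)$ that have finite index.

If $L(B)$ or $R(B)$ has finite index, then $B$ occurs in no derivation of a word of value $g$. Otherwise, inserting a suitable conjugate of $g^{-1}$ would produce a word of value $1$.

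Delete these nonterminals, and then those that no longer derive a word. The groups $L(B)$ and $R(B)$ can only shrink, so Lemma 6.2 applies. But the start symbol still derives the infinitely many words $h(w)$ with $[w]=g$, a contradiction. ∎

It remains to prove Lemma 6.2.

**Overall strategy.** Every pump has a neutral power. By Lemma 3.1, all contexts within a component are therefore reversible.

Choose $h$ with as many $h$-short nonterminals as possible, and suppose that some nonterminal is not $h$-short. Take a lowest component $\mathcal C$ containing such a nonterminal. We will construct a padding $h'$ with $h'(\Sigma^*)\subseteq h(\Sigma^*)$ that makes all of $\mathcal C$ short. This contradicts the choice of $h$.

Below, a *tree* has its root in $\mathcal C$, and its yield is a factor of a word in $h'(\Sigma^*)$. Its nodes outside $\mathcal C$ have at most $k_0$ letters, for a constant $k_0\ge1$ independent of $h'$.

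We use one simple fact. Given a finite set $Z$ of right cosets of an infinite-index subgroup, some loop in $h(\Sigma^*)$ leaves $Z$ from every starting coset in $Z$. To obtain it, concatenate one loop $h(w\bar w)$ for each starting coset. We call it an *exit loop*. By concatenation, one loop can serve finitely many such sets.

**Blocks of different scales.** We will take
$$h'(s)=h(s)\,u_1\tau_1^{n_1}v_1\cdots u_q\tau_q^{n_q}v_q,$$
where $u_j,\tau_j,v_j\in h(\Sigma^*)$, each $\tau_j$ is a loop, and $[u_jv_j]=1$. The displayed factors $\tau_j^{n_j}$ are the *blocks of level $j$*.

**Claim 6.3.** *Given the words $u_j,\tau_j,v_j$, the exponents can be chosen, all arbitrarily large, so that the following holds. Suppose one side of a context in a tree lies in a block of level $j$ and covers at least a third of it, while the other side meets no block of level $j$. Then some segment of the spine produces a whole copy of $\tau_j$ on the first side, while its other side is empty or lies in a block of level below $j$.*

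*Proof.* Choose $n_q,\dots,n_1$ in this order. On the other side, label each cut strictly inside a block of level below $j$ by that block, and give every other cut its own label. The number of labels has a bound $\lambda$ independent of $n_1,\dots,n_j$.

The spine splits into at most $\lambda$ segments of constant label. The steps between segments add nothing to the first side. For $n_j\ge6\lambda$, one segment thus produces at least $2|\tau_j|$ letters on the first side. ∎

**Case I: No rule $C\to C'C''$ has all three nonterminals in $\mathcal C$.** Take $q=4$ and all $u_j,v_j$ empty. We choose $\tau_1,\dots,\tau_4$ in this order.

Only finitely many values occur among the empty word and the factors of powers of $\tau_i$ with $i<j$. Consider the contexts from $C\in\mathcal C$ to $\mathcal C$, occurring in trees, whose right side is such a word. By Lemma 3.1, their left values lie in finitely many right cosets of $L(C)$. This applies to their initial parts too, and their side trees have at most $k_0$ letters. So the values of all prefixes of their left sides lie in a fixed finite set of cosets.

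Let $\tau_j$ be an exit loop for these sets, and for the corresponding sets for $R(C)$. (A loop and its inverse visit the same cosets.) Then no segment as in the conclusion of Claim 6.3 has its spine in $\mathcal C$.

The $\mathcal C$-nodes of a tree form a path, whose last node $\omega$ has at most $2k_0$ letters. If the yield is long enough, there is a lowest node such that one side of the context from it to $\omega$ contains a whole block. Let $j$ be the level of this block. As blocks are much longer than $k_0$, neither side contains any other whole block.

The opposite side meets no block of level $j$. Otherwise, the three blocks in between would all meet the yield of $\omega$, which would then contain the middle one. Since side trees are small, a part of this context satisfies the hypothesis of Claim 6.3. This is a contradiction, so yields are bounded.

**Case II: Some rule has all three nonterminals in $\mathcal C$.** For $C\in\mathcal C$ there is now a derivation $C\Rightarrow^*uCu'Cv$ with terminal words $u,u',v$. Let $y,y'$ be values of words derived from $C$. Substituting them for the first $C$ and comparing the resulting pumps gives $[u]y'y^{-1}[u]^{-1}\in L(C)$. Moreover, $[u]$ is itself the left value of a pump, so it normalises $L(C)$. Hence all values derived from $C$ lie in one coset $L(C)y_C$.

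Fix $C_0\in\mathcal C$ and put $N=L(C_0)$. Let $X$ be the Schreier graph of the right cosets of $N$. It is infinite, connected and locally finite. The first projection $S$ of $K(C_0)$ normalises $N$, so left multiplication by elements of $S$ gives label-preserving automorphisms of $X$.

For each $C\in\mathcal C$, fix the left value $f_C$ of a context from $C_0$ to $C$. Given a tree with root $C$, draw the surrounding word of $h'(\Sigma^*)$ as a path in $X$, with the yield starting at $Nf_C$.

By Lemma 3.1, a node labelled $C'\in\mathcal C$ has its left end at a vertex $Ns$ with $s\in Sf_{C'}$ and $N=sL(C')s^{-1}$. Its right end is therefore $Nsy_{C'}$. Also, every cut is within $k_0$ letters of an end of a $\mathcal C$-node. This gives two facts, with bounds independent of $h'$:

- the two ends of every node are at distance at most a constant $k_2$ in $X$;
- the yield stays in a fixed finite set of $S$-orbits.

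If $S$ has infinite index, take $h'(s)=h(s)\tau$, where $\tau$ is an exit loop for this set of cosets of $S$. No yield contains $\tau$, and we are done. So assume that $X$ has finitely many $S$-orbits $O_0,\dots,O_{m-1}$.

*Straight blocks.* Call a path *$\ell$-straight* if all its subpaths of length $\ell$ are geodesic. On a geodesic ray in $X$, choose two vertices in the same orbit that are followed by the same $\ell$ letters. Repeating the word between them forever, starting from the first vertex, gives an $\ell$-straight path. Since $G$ is a torsion group, a power of this word is a loop.

Take $q=2m$. For $j=1,\dots,q$, let $z_j$ be such a loop for a number $\ell_j$ specified below. Let $c_j$ be a word leading from $O_{j\bmod m}$ to the orbit in which this straight path starts. Put $u_j=h(c_j)$, $\tau_j=h(z_j)$ and $v_j=h(\bar c_j)$.

A block of level $j$ is *straight* if the preceding $u_j$ starts in $O_{j\bmod m}$. All $u_j$ within one image $h'(s)$ start at the same vertex. Hence any $2m-1$ consecutive blocks include a straight one.

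Let $\kappa=\max_s|h(s)|$ and $k_3=\kappa(k_2+2+2\kappa)$. In a straight block of level $j$, a factor of length $n\le\ell_j$ has its ends at distance at least $n/\kappa-2-2\kappa$. Choose the $\ell_j$ successively so that
$$\ell_j>2(k_2+k_3)+\sum_{i<j}|\tau_i|.$$
Then no subtree inside a straight block has a number of letters in $(k_3,2k_3]$. So all such subtrees have at most $k_3$ letters.

*No yield contains a straight block.* Otherwise, take a minimal node containing a whole straight block $\beta$, of level $j$. One child contains at least half of $\beta$; by symmetry, say the left one. This child contains no whole straight block. It therefore meets no other block of level $j$, since $2m-1$ blocks would lie in between.

From this child, follow the nodes that contain both the first letter of $\beta$ and the letter before it. They form the spine of a context whose right side trees lie in $\beta$, and so have at most $k_3$ letters each. The last node also has at most $k_3$ letters of $\beta$. Hence Claim 6.3 applies to this context.

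Consider the segment it provides. Every vertex of its copy of $\tau_j$ is within distance $k_2+k_3$ of its left side, and that side has diameter at most $\sum_{i<j}|\tau_i|$. So this copy of $\tau_j$ has diameter less than $\ell_j$, contradicting straightness.

Thus yields are bounded in this case too, and Lemma 6.2 is proved. ∎

## 7 Conclusion

The groups $\mathbb Z^2*\mathbb Z$ and $\mathbb Z\wr\mathbb Z^2$ and the infinite torsion groups are not coCF, and neither is any group with a finitely generated subgroup of one of these kinds. In particular, none of them refutes Lehnert's conjecture.

We do not settle Lehnert's conjecture itself, nor the wreath product conjecture of [8] for arbitrary top groups. A natural next question is whether the actions of Proposition 3.3 can always be realised by prefix replacements.

## A Missing proofs

*Proof of Lemma 2.1.* Descend from the root, always to a child with the most marked letters. Each step retains at least half of them. So the branch has more than $\nu\lambda^2$ nodes with pairwise different numbers of marked letters. Two of these nodes agree in their nonterminal and in the labels of both ends. The context between them is the required pump. ∎

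*Proof of Lemma 4.4.* Let $m$ be as in Lemma 4.3, and $D$ as in the proof of Theorem 4.1. Extend the grammar by the rules $B\to\#_dB$ for $d\in D\cap L(B)$ and $B\to B\#_d$ for $d\in D\cap R(B)$, where the $\#_d$ are new letters. Call the resulting language $\mathcal L_1$.

Replacing each $\#_d$ in a word of $\mathcal L_1$ by any power of $d$, independently, gives a nontrivial value. This is because each use of a new rule can be replaced by a pump of the original grammar.

Consider the regular substitution that fixes the letters of $\Sigma$, sends $d$ and $\bar d$ to $w_d$ and $\bar w_d$, and sends $\#_d$ to $\{u\#_dv\mid uv\in\tau_m^*\}$. The language $\mathcal L_2$ of words with some image in $\mathcal L_1$ is context-free, by closure under rational transductions. Since $A$ is abelian, $\mathcal L_2$ has the same replacement property as $\mathcal L_1$.

Let $w$ be a word of nontrivial value over the alphabet of the lemma. Replace its letters $d,\bar d$ by $w_d,\bar w_d$, and each $\#$ by a block $\tau_m^n$ with $n$ large. By Lemmas 3.2 and 4.3, the new rules can place one letter $\#_d$ in each block. So the letters $\#$ of $w$ can be given subscripts that put $w$ into $\mathcal L_2$.

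Finally, take a grammar for $\mathcal L_2$ in Chomsky normal form, and replace each rule $E\to\#_d$ by the three rules $E\to\#$, $E\to d$ and $E\to\bar d$. This grammar generates all words of nontrivial value, and no others. ∎
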